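\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem*{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\oD}{\overline D}

\title{Smoothly bounded domains with automorphism groups of exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32M05, 32T25, 32V40, 37D25}

\begin{document}
\begin{abstract}
We show that a smoothly bounded domain in $\C^n$ is biholomorphic to a polynomial ellipsoid exactly when its boundary-smooth automorphisms form a group of exponential growth. One hyperbolic element suffices. No pseudoconvexity is assumed, and analytic discs in the boundary are not excluded in advance. This proves the hyperbolic case of the Greene--Krantz and Bedford--Pinchuk conjectures for one-parameter groups and for CR automorphisms, and it proves both conjectures for circular domains containing the origin.
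\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Throughout, $D\subset\C^n$, $n\ge2$, is a bounded domain with $C^\infty$ boundary. We write $D=\{\delta>0\}$, where $\delta$ is smooth and $d\delta\ne0$ on $\partial D$. The holomorphic automorphisms of $D$ form a Lie group $\Aut(D)$, which acts properly on $D$. Its identity component is $\Aut_0(D)$.

The standard domains with non-compact $\Aut(D)$ are the \emph{polynomial ellipsoids}
\begin{equation}\label{ell}
E_P=\{(z,w)\in\C^{n-1}\times\C:\ |w|^2+P(z)<1\},\qquad P(z)=\sum a_{\alpha\beta}z^\alpha\bar z^\beta .
\end{equation}
Here $P(z)>0$ for $z\neq0$, and the sum runs over $\sum\alpha_j/m_j=\sum\beta_j/m_j=1$ for some positive integers $m_j$. These domains need not be pseudoconvex. Bedford and Pinchuk \cite{BP2} suggested that there are no other examples up to biholomorphism. Greene and Krantz \cite{GK} conjectured that an orbit of $\Aut(D)$ can accumulate only at points of finite type in the sense of \cite{DA}.

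Results in this direction usually start from a restriction on the shape of $D$. Wong \cite{W} and Rosay \cite{R} treated strongly pseudoconvex domains. Bedford and Pinchuk \cite{BP1,BP2} treated pseudoconvex domains of finite type that have Levi corank at most one or are convex. Fu, Isaev and Krantz \cite{FIK} proved both conjectures for Reinhardt domains. For automorphisms of hyperbolic type, the closest results are the following. Zimmer \cite{Z1} showed that a convex $D$ is a polynomial ellipsoid if its limit set meets two closed complex faces. He also showed \cite{Z2} that a pseudoconvex domain of finite type with a hyperbolic automorphism has a weighted homogeneous polynomial model. Such a model was obtained in \cite{KK,KY} from the assumption that a boundary-smooth automorphism contracts all directions at a boundary point.

We place no restriction on the shape of $D$. Let $\Aut(\oD)$ be the group of automorphisms that extend to $C^\infty$ diffeomorphisms of $\oD$. It contains $\Aut_0(D)$ by Proposition~\ref{smooth}, so it is an open subgroup of $\Aut(D)$. For $g\in\Aut(\oD)$, the function $\lambda_g=(\delta\circ g)/\delta$ is smooth and positive on $\oD$. We write $S^k$ for the set of products of $k$ elements of $S$. A Lie group has \emph{exponential growth} if $\limsup m(S^k)^{1/k}>1$ for some compact set $S$, where $m$ is left Haar measure.

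\begin{thm}
For a bounded domain $D\subset\C^n$ with $C^\infty$ boundary the following are equivalent.
\begin{enumerate}
\item[(i)] There are a compact set $S\subset\Aut(\oD)$, a point $p\in D$ and $c>0$ such that $\min_{g\in S^k}\delta(g(p))\le e^{-ck}$ for infinitely many $k$.
\item[(ii)] $\Aut(\oD)$ has exponential growth.
\item[(iii)] Some $g\in\Aut(\oD)$ fixes a point $q\in\partial D$ with $\lambda_g(q)\ne1$.
\item[(iv)] $D$ is biholomorphic to a polynomial ellipsoid.
\end{enumerate}
If they hold, the map in \textup{(iv)} can be chosen to be a diffeomorphism of the closures, and every point of $\partial D$ has finite type.
\end{thm}

When $S=\{g\}$, condition (i) is what we mean by saying that $g$ is \emph{hyperbolic}. The next two statements involve no hypothesis on the boundary behaviour of automorphisms.

\begin{cor}\label{c1}
Either $D$ is biholomorphic to a polynomial ellipsoid or $\Aut_0(D)$ has polynomial growth. The first case occurs if an orbit of a one-parameter group approaches $\partial D$ exponentially fast. It also occurs if $\Aut(D)$ has a Lie subgroup that is non-compact, connected and simple, or is locally isomorphic to the $ax+b$ group.
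\end{cor}

\begin{cor}\label{c2}
A smoothly bounded circular domain that contains the origin and has non-compact automorphism group is linearly equivalent to a polynomial ellipsoid.
\end{cor}

The third is an analogue, for embedded hypersurfaces with arbitrary Levi form, of Schoen's theorem \cite{S} on strongly pseudoconvex CR manifolds.

\begin{cor}\label{c3}
The group of smooth CR diffeomorphisms of a compact connected smooth real hypersurface in $\C^n$ is an amenable unimodular Lie group, unless the hypersurface is CR diffeomorphic to some $\partial E_P$.
\end{cor}

\noindent\textbf{Remark.} The theorem falls short of the full conjectures in two ways. It does not cover groups whose orbits approach $\partial D$ subexponentially, such as a single parabolic flow. It also says nothing about automorphisms outside $\Aut_0(D)$ that fail to be smooth on $\oD$, if any exist.
\medskip

The main difficulty is that (i) controls only the normal direction. The automorphisms might converge to a non-constant map onto an analytic set in $\partial D$. This does happen for the unbounded domain in \cite[Example 2]{FIK}, and for the product of a disc with a compact Riemann surface, so the argument has to be global. We take an invariant measure that maximizes the normal contraction rate plus a small multiple of the mean of $|z|^2$. We then show that the maximum is also attained by the orbit of an interior point. Strict plurisubharmonicity of $|z|^2$ now forces contraction in every direction. This is Proposition~\ref{sink}, the main new step.

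The following example shows that the remaining parabolic case is sensitive to the smoothness of the boundary.
\medskip

\noindent\textbf{Example.} Map the convex domain $\{\re W>e^{|Z|^2}\}\subset\C^2$ by $w=1/W$, $z=Z/\ell$, where $\ell=1+\log W$. The image is a bounded pseudoconvex domain, and its boundary is real analytic except at $0$. The orbits of $W\mapsto W+it$ tend to $0$. Put $x=\re w$ and $s=-\log|w|$. Away from $0$ the boundary is given by
\[
F=\log x+2s-|z|^2|\ell|^2=0 .
\]
There $|z|^2\bar\ell=(s+\log(x/|w|))/\ell$, which gives $2xF_w=1+O(1/s)$ and $xF_z\to0$ as $s\to\infty$. So the boundary is $C^1$ at $0$ as well. On $\{\im w=0\}$ it satisfies $x\asymp\exp(-1/|z|^2)$. Thus an orbit accumulation point of a $C^1$ domain can be exponentially flat. \qed

\section{Proof of Theorem}

The flow of a holomorphic vector field $X$ means the flow of $\dot z=X(z)$. We call $X$ \emph{complete} if its flow exists for all real times. The proof rests on two propositions, which are proved in Sections 2 and 3.

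\begin{prop}\label{smooth}
Every complete holomorphic vector field on $D$ is smooth on $\oD$. Consequently $\Aut_0(D)\subset\Aut(\oD)$, and the action $\Aut(\oD)\times\oD\to\oD$ is smooth.
\end{prop}

A fixed point $q$ of $g$ is a \emph{sink} if all eigenvalues of $dg(q)$ have modulus less than $1$.

\begin{prop}\label{sink}
Let $S\subset\Aut(\oD)$ be compact and $c>0$. Suppose that $\min\{\lambda_g(z):g\in S^k,\ z\in\oD\}\le e^{-ck}$ for infinitely many $k$. Then some element of $\bigcup_{k\ge1}S^k$ has a sink on $\partial D$.
\end{prop}

\begin{lem}
We have \textup{(iv)}$\Rightarrow$\textup{(ii)}$\Rightarrow$\textup{(i)}.
\end{lem}

\begin{proof}
A connected Lie group has polynomial growth if every operator $\operatorname{ad}X$ has purely imaginary spectrum, and exponential growth otherwise \cite{G,J}. The M\"obius transformations of the variable $w$ lift to $E_P$, so the Lie algebra of $\Aut_0(E_P)$ contains $\mathfrak{su}(1,1)$. With Proposition~\ref{smooth} this gives (iv)$\Rightarrow$(ii).

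Fix a closed ball $B\subset D$ centred at $p$. The set $Q=\{g\in\Aut(\oD):g(p)\in B\}$ is compact. By the Cauchy estimates for $g^{-1}$, there is $c>0$ such that $\delta(g(p))\ge\epsilon$ and $|h(p)-g(p)|\le c\epsilon$ imply $h\in gQ$. Hence $\{g:\delta(g(p))\ge\epsilon\}$ is covered by $O(\epsilon^{-2n})$ left translates of $Q$. This gives (ii)$\Rightarrow$(i).
\end{proof}

Each of (i) and (iii) implies the hypothesis of Proposition~\ref{sink}; for (iii) take $S=\{g,g^{-1}\}$. At a boundary fixed point, $\lambda_g(q)$ is an eigenvalue of $dg(q)$, so a boundary sink gives (iii). It remains to deduce (iv) and the last sentence of the theorem from the existence of a boundary sink.

The next lemma is essentially the theorem of \cite{KK,KY}. We prove it in the form that we need. Given weights $\mu_j>0$ for $z_j,\bar z_j$ and weight $1$ for $w,\bar w$, put $\Delta_t(z,w)=(t^{\mu_1}z_1,\dots,t^{\mu_{n-1}}z_{n-1},tw)$.

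\begin{lem}\label{model}
Let $g\in\Aut(\oD)$ have a sink $q\in\partial D$, and let $\lambda=\lambda_g(q)$. Then there are weights $\mu_j\in(0,\frac12]$, a real polynomial $P(z)$ of weight $1$ without pluriharmonic terms, and a biholomorphism
\[
\Psi:M=\{\im w>P(z)\}\to D
\]
that extends to a smooth embedding $\overline M\to\oD$ with $\Psi(0)=q$. The field $V=\Psi_*\partial_w$ satisfies $g_*V=\lambda V$.
\end{lem}

\begin{proof}
Let $q=0$. The Taylor series of $g$ is formally holomorphic. By the Poincar\'e--Dulac theorem, a formal map $\hat\Phi$ tangent to the identity conjugates it to a polynomial map $G$ that commutes with the semisimple part of $dg(0)$. Since $\partial\delta(0)$ is an eigencovector with eigenvalue $\lambda$, we can diagonalize that semisimple part in coordinates $(z,w)$, $w=u+iv$, with $d\delta(0)=dv$. Define $\mu_j$ so that the eigenvalue of $z_j$ has modulus $\lambda^{\mu_j}$.

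Then $G$ preserves weights, and its eigenvalues on the polynomials of weight $s$ have modulus $\lambda^s$. So $G$ is a polynomial automorphism, and $G^k\to0$ exponentially fast on compact sets. The maps $G^{-k}$ have bounded degree, and their coefficients grow at most exponentially.

Let $\Phi_N$ be the Taylor polynomial of $\hat\Phi$ of degree $N$, so that $G^{-1}\circ\Phi_N\circ g-\Phi_N$ vanishes to order $N+1$. On a small neighbourhood $U$ of $0$ in $\oD$ we have $|g^k|\le C\theta^k$ with $\theta<1$, and each $C^l$ norm of $g^k$ grows at most exponentially. Hence consecutive terms of the sequence $G^{-k}\circ\Phi_N\circ g^k$ differ in $C^l(U)$ by $O(C_l^k\theta^{k(N-l)})$, with $C_l$ independent of $N$. For large $N$ the sequence converges in $C^l(U)$, and by the same estimate its limit $\Phi$ does not depend on $N$. Thus $\Phi$ is smooth on $U$ and holomorphic in the interior. It satisfies $d\Phi(0)=I$ and $\Phi\circ g=G\circ\Phi$.

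Near $0$ we have $\Phi(U)=\{v\ge\phi(z,u)\}$, where $\phi$ vanishes to second order. Let $\hat\phi$ be its Taylor series. The formal ideal generated by $v-\hat\phi$ is $G$-invariant. In each jet space, different weights correspond to eigenvalues of $G$ of different moduli. So the ideal contains each weighted component of $v-\hat\phi$. An element of the ideal that does not involve $v$ is zero. Therefore $\hat\phi$ is a polynomial $P(z)$ of weight $1$, and $(v-P)\circ G=\lambda(v-P)$.

For $y$ near $0$ on $\{v=\phi\}$, the quantity $\lambda^k(v-P)(y)=(\phi-P)(G^ky)$ decays faster than every exponential. So $\phi=P$ near $0$. By the Montel and identity theorems, $g^k\to0$ on all of $D$. Hence the formula $\Psi=g^{-k}\circ\Phi^{-1}\circ G^k$, with $k$ large, defines a smooth embedding of $\overline M$ that maps $M$ onto $D$. A substitution $w\mapsto w+h(z)$ of weight $1$ removes the pluriharmonic terms of $P$.

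Since $P=O(|z|^2)$, the discs $\zeta\mapsto(c\sqrt t\,\zeta e_j,it)$, $|\zeta|<1$, lie in $M$ for a fixed small $c$ and all small $t$. So do their images $(ct^{1/2-\mu_j}\zeta e_j,i)$ under $\Delta_{1/t}$. The Cauchy estimates for $\Psi$ now give $\mu_j\le\frac12$. In particular $G$ has the form $(G'(z),\lambda w+G''(z))$, which proves the last assertion.
\end{proof}

We fix such a model and put $\varrho=\im w-P$. A polynomial vector field $X$ has \emph{weight} $\kappa$ if $(\Delta_t)_*X=t^{-\kappa}X$.

\begin{lem}\label{second}
There is a polynomial vector field $X$ of weight $\kappa>0$ that is complete on $M$, has no zeros in $M$, and satisfies
\begin{equation}\label{tan}
\re(X\varrho)=0,\qquad\re(iX\varrho)\ge0\qquad\text{on }\partial M .
\end{equation}
\end{lem}

\begin{proof}
The map $h=\Psi\circ\Delta_e\circ\Psi^{-1}$ lies in $\Aut_0(D)\subset\Aut(\oD)$. We first show that it is hyperbolic. Let $\nu=|w|^2+\sum|z_j|^{2/\mu_j}$. Since $\Psi$ is a bounded immersion of $\overline M$, the Kobayashi metric of $M$ dominates a multiple of the Euclidean metric at the points of $M\cap\{\nu=1\}$. By homogeneity it dominates a multiple of $|d\log\nu|$ everywhere. So the Kobayashi distance satisfies $k_D(p,h^k(p))\ge ck$. The standard bound $k_D(p,\cdot)\le C-\frac12\log\delta$ shows that $\delta(h^k(p))$ decays exponentially.

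By Proposition~\ref{sink}, some power $h^m$, $m\ge1$, has a boundary sink. Lemma~\ref{model}, applied to $h^m$, gives a complete field $V'$ on $D$ without zeros. It satisfies $h^m_*V'=e^{-m\kappa}V'$ for some $\kappa>0$, and the forward flow of $iV'$ preserves $D$. By Proposition~\ref{smooth}, the field $X=\Psi^*V'$ is smooth on $\overline M$, and \eqref{tan} follows. We have $(\Delta_{e^m})_*X=e^{-m\kappa}X$. So the Taylor series of $X$ at $0$ is a polynomial field of weight $\kappa$. The remainder is flat at $0$ and obeys the same relation, hence it vanishes.
\end{proof}

\begin{lem}\label{one}
We have $\kappa=1$, and $X(0,w)$ is a non-zero real multiple of $w^2\partial_w$.
\end{lem}

\begin{proof}
Suppose that $\kappa$ is not an integer. Put $l=\lceil\kappa\rceil$ and $\mu=l-\kappa$. Counting weights, we get $X(0,w)=w^l\sum_{\mu_j=\mu}c_j\partial_{z_j}$. Some $c_j$ is non-zero, so $\mu\le\frac12$. The field $Z=\partial_w^lX$ has weight $-\mu$. Its coefficients have weights less than $1$, so they do not involve $w$. Also $Z(0)\ne0$.

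Since $Z=l!\lim_{s\to+\infty}s^{-l}X(z,w+s)$, the field $Z$ satisfies \eqref{tan}. It does so on all of $\C^n$, because $Z\varrho$ is independent of $w$. Having negative weight, $Z$ has a polynomial complex flow. Put $\psi(s,w)=\exp(sZ)(0,w)$. Then
\[
\varrho(\psi(s,w))=\im w+f(\im s),
\]
where $f$ is a non-decreasing polynomial, homogeneous of degree $1/\mu\ge2$. So either $f=0$ or $f(y)=cy^d$ with $c>0$ and $d\ge3$ odd. In both cases the convex hull of the tube $\{\im w+f(\im s)>0\}$ contains $\C\times\{i\}$. By Bochner's tube theorem, the bounded map $\Psi\circ\psi$ has a bounded extension to this hull. It is therefore constant on $\C\times\{i\}$, which contradicts $Z(0)\neq0$.

Thus $\kappa$ is an integer, and $X(0,w)=cw^{1+\kappa}\partial_w$ with $c\ne0$. This field is complete on the upper half-plane, so $\kappa=1$ and $c$ is real.
\end{proof}

The induction on signatures in the next proof is taken from \cite{BP2}. It is used there when $P\ge0$ and $\{P=0\}$ contains no complex curve. We finish differently, so as to avoid these hypotheses.

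\begin{prop}\label{bal}
The polynomial $P$ has the form required in \eqref{ell}, with $\mu_j=1/(2m_j)$.
\end{prop}

\begin{proof}
Note that $P\neq0$, since $M$ contains no complex line. By Lemma~\ref{one}, a real multiple of $X$ equals
\[
(w^2+wb+a)\partial_w+wB+A .
\]
Here $b(z)$ and $a(z)$ are holomorphic polynomials of weights $1$ and $2$, while $B$ and $A$ are holomorphic fields in $z$ of weights $0$ and $1$. At $w=u+iP$, the equality in \eqref{tan} reads
\[
2uP+u\im b+P\re b+\im a=2u\re(BP)-2P\im(BP)+2\re(AP).
\]
The fields $A$ and $B$ vanish at $0$, so $AP$ and $BP$ have no pluriharmonic terms. Hence $b=0$ and $a=0$. With $K=\im(BP)$ we obtain
\begin{equation}\label{dar}
BP=P+iK,\qquad (A+\bar A)P=2PK .
\end{equation}

The \emph{signature} of $z^\alpha\bar z^\beta$ is $\sum\mu_j(\alpha_j-\beta_j)$. Write $P=\sum P_\sigma$ and $K=\sum K_\sigma$ according to signature. Only values $|\sigma|<1$ occur, and $K_\sigma=i(\bar BP_\sigma-P_\sigma)$. The field $A$ raises signatures by $1$, and $\bar A$ lowers them by $1$. So \eqref{dar} gives
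\[
AP_\sigma=2\sum_{\sigma'+\sigma''=\sigma+1}P_{\sigma'}K_{\sigma''},
\]
where necessarily $\sigma',\sigma''>\sigma$. The polynomials killed by some power of $A$ form an algebra that is stable under $\bar B$. By downward induction on $\sigma$, this algebra contains every $P_\sigma$ and $K_\sigma$.

Being real, $P$ and $K$ are also killed by a power of $\bar A$, and hence by a power of $W=A+\bar A$. So $\mathbf p(s)=e^{sW}P$ and $\mathbf k(s)=e^{sW}K$ are polynomials in $s$. They satisfy $\mathbf p'=2\mathbf p\mathbf k$, and comparison of degrees gives $K=0$. Thus $BP=P$.

Let $\mathcal E=\sum\mu_jz_j\partial_{z_j}$, so that $2\re(\mathcal EP)=P$. The fields $iB$ and $B-2\mathcal E$ have weight $0$, so they are complete on $\C^{n-1}$. Their flows preserve $P$, and hence act on $M$ fixing $(0,i)$. By Cartan's theorems, their linear parts are diagonalizable with purely imaginary eigenvalues, and these linear parts determine the fields. But $B$ commutes with $\mathcal E$, so the linear part of $B-2\mathcal E$ also has real eigenvalues. Therefore $B=2\mathcal E$ and $2\mathcal EP=P$. This says that every monomial of $P$ has signature $0$.

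If $P(z)\le0$ for some $z\neq0$, then the entire curve $s\mapsto((e^{\mu_js}z_j)_j,i)$ lies in $M$, which is impossible. So $P>0$ away from $0$. Restricting $P$ to the $z_j$-axis shows that $1/(2\mu_j)$ is an integer.
\end{proof}

We now finish the proof of the theorem. The Cayley transform
\[
z_j\mapsto z_j\Bigl(\frac2{w+i}\Bigr)^{1/m_j},\qquad w\mapsto\frac{w-i}{w+i}
\]
maps $\overline M$ diffeomorphically onto $\overline{E_P}\setminus\{(0,1)\}$. So there is a biholomorphism $F:E_P\to D$ that is a smooth local diffeomorphism of the closures away from $(0,1)$. The involution $\iota(z,w)=(z,-w)$ lies in $\Aut_0(E_P)$, so $F\iota F^{-1}\in\Aut(\oD)$. The identity $F=(F\iota F^{-1})\circ F\circ\iota$ shows that $F$ is a smooth local diffeomorphism at $(0,1)$ too. Being bijective on the interiors, $F$ is a diffeomorphism of the closures.

The compact real-analytic hypersurface $\partial E_P$ has finite type \cite{DF,DA}. Type is invariant under formal holomorphic changes of coordinates, so $\partial D$ has finite type. The theorem is proved. \qed

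\begin{proof}[Proof of the corollaries]
Corollary~\ref{c1} follows from the theorem, Proposition~\ref{smooth} and \cite{G,J}. Indeed, each of the subgroups named there has elements $X$ and $Y\neq0$ in its Lie algebra with $[X,Y]=Y$.

For Corollary~\ref{c2}, recall from \cite{BKU} that the orbit of $0$ in a bounded circular domain is a bounded symmetric domain in a linear subspace. Here the orbit has positive dimension, and $\Aut_0(D)$ acts on it properly and transitively. So $\Aut_0(D)$ has exponential growth, and there is a biholomorphism $F:D\to E_P$. Maximal compact tori of $\Aut_0(E_P)$ are conjugate. We may therefore assume that $F$ carries the circle action of $D$ to one that commutes with the scalar circle action on $E_P$. Each of these actions has just one fixed point, so $F(0)=0$. By Cartan's theorem, $F$ is linear.

In Corollary~\ref{c3} the hypersurface bounds a domain $D$, and the Bochner--Hartogs theorem identifies its CR group with $\Aut(\oD)$. A Lie group without exponential growth is amenable and unimodular \cite{G}.
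\end{proof}

\section{Proof of Proposition 1.1}

The Bergman projection of $D$ may be irregular \cite{Ba}, so we argue directly. In this section and the next, we assume that $D$ lies in the unit ball and that $\delta\le1$. Put $\|f\|_N=\sup_D\delta^N|f|$.

We begin with a standard integration by parts (cf.\ \cite{Be,St}). Let $f$ be holomorphic with $\|f\|_N<\infty$, and let $\psi\in C^\infty(\oD)$. Put
\[
I_\epsilon(f,\psi)=\int_{\{\delta=\epsilon\}}f\psi\,\frac{d\sigma}{|\nabla\delta|}.
\]
Choose a smooth $(0,1)$ field $L$ with $L\delta=1$ near $\partial D$. The divergence theorem gives $\frac d{d\epsilon}I_\epsilon(f,\psi)=I_\epsilon(f,\dv(\psi L))$. So every derivative of $I_\epsilon$ is $O(\epsilon^{-N})$. Integrating $N+1$ times, we see that $I_\epsilon(f,\psi)$ and $\int_{\{\delta>\epsilon\}}f\psi$ have limits as $\epsilon\to0$, and that
\begin{equation}\label{bell}
|I_\epsilon(f,\psi)|+\Bigl|\int_{\{\delta>\epsilon\}}f\psi\Bigr|\le C\|f\|_N\|\psi\|_{C^{N+1}} .
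\end{equation}

Let $X=\sum X_j\partial_j$ be a complete holomorphic field on $D$, with flow $h_t$.

\begin{lem}\label{growth}
For $N=3n+2$ we have $\|X\|_N<\infty$. Moreover, $\re(X\delta)$ has boundary value zero in the sense of distributions.
\end{lem}

\begin{proof}
Let $J_t=\det dh_t$. The operators $U_tu=J_t\cdot(u\circ h_t)$ form a strongly continuous unitary group on the Bergman space. Fix a finite set of holomorphic polynomials $u$ that contains $1,z_1,\dots,z_n$. Let $f_t$ be the vector with components $U_tu-u$, and let $a=a(t)=\|f_t\|_N$. Then $a(t)\to0$ as $t\to0$. By unitarity and \eqref{bell},
\[
\|U_tu-u\|_{L^2}^2=-2\re\int_D(U_tu-u)\bar u\le Ca .
\]
The mean value inequality gives $|f_t|\le Ca^{1/2}\delta^{-n}$.

Suppose $a>0$, and let $z$ be a point where $\delta^N|f_t|=a$. There $a^{1/2}\le C\delta^{2n+2}$, so $|f_t(z)|\le Ca^{1/4}\delta(z)$. For small $t$ it follows that
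\[
|J_t(z)-1|+|h_t(z)-z|\le Ca^{1/4}\delta(z).
\]
By the Cauchy estimates, $|U_tf_t-f_t|\le Ca^{5/4}\delta^{-N}$ at $z$. Since $f_{2t}=f_t+U_tf_t$, we obtain
\[
a(2t)\ge2a(t)\bigl(1-Ca(t)^{1/4}\bigr).
\]
Iteration gives first $a(t)=O(|t|^{1/2})$, and then $a(t)=O(|t|)$. Hence $(U_tu-u)/t$ is bounded in $\|\cdot\|_N$, and it converges in $\|\cdot\|_{N+1}$ to $\dv(uX)=\sum\partial_j(uX_j)$. The identity $X_j=\dv(z_jX)-z_j\dv X$ proves the first assertion.

For holomorphic polynomials $u,v$ we have $\int(U_tu-u)\bar v=\int u\,\overline{(U_{-t}v-v)}$. Divide by $t$ and let $t\to0$, using \eqref{bell}. This gives
\[
\lim_{\epsilon\to0}\int_{\{\delta>\epsilon\}}\bigl(\dv(uX)\,\bar v+u\,\overline{\dv(vX)}\bigr)=0 .
\]
By the divergence theorem, $\int_{\{\delta=\epsilon\}}\re(X\delta)\,u\bar v\,d\sigma/|\nabla\delta|\to0$. The products $u\bar v$ span a dense subspace of $C^\infty(\oD)$, so the second assertion follows from \eqref{bell}.
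\end{proof}

Write $\nabla^kX$ for the array of holomorphic derivatives of order $k$.

\begin{lem}\label{normal}
Let $q\in\partial D$, and let $e\in\C^n$ satisfy $\partial\delta(q)e\ne0$. For $k\ge1$ put $Y=\partial_e^kX$. Then near $q$
\[
|Y\delta|\le C\Bigl(\delta\,|\nabla^kX|+\sum_{i<k}|\nabla^iX|+1\Bigr).
\]
\end{lem}

\begin{proof}
Take linear coordinates $(z',w)$ with $\partial_w=\partial_e$. Call a function \emph{flat} if it vanishes to infinite order on $\partial D$. Since $\partial\delta/\partial\bar w\ne0$, every smooth function on $\partial D$ near $q$ has a smooth extension whose $\bar w$-derivative is flat. Extending a real parameter of the arcs $\partial D\cap\{z'=\text{const}\}$ in this way, we get smooth coordinates $(z',\zeta)$ in which $D=\{\im\zeta>0\}$. Lemma~\ref{growth} holds for every defining function, and the present claim does not depend on that choice. So we may take $\delta=\im\zeta$ near $q$.

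Let $b_j$ be such an extension of $\partial_j\delta|_{\partial D}$, and put $H=\sum b_jX_j$. All derivatives of $X$ have polynomial growth, so $\partial H/\partial\bar\zeta$ is smooth and flat. Apply the argument for \eqref{bell} on each slice $z'=\text{const}$. It shows that $H$ has a distribution boundary value on each slice, with convergence uniform in $z'$. By Lemma~\ref{growth}, Fubini's theorem and continuity in $z'$, each of these boundary values has real part zero.

Extend $H$ by $H(z',\bar\zeta)=-\overline{H(z',\zeta)}$. On each slice this defines a distribution, whose order and size are bounded uniformly in $z'$. There is no jump across the real axis, so its $\bar\zeta$-derivative is smooth, again with uniform bounds. By ellipticity of $\partial/\partial\bar\zeta$, the function $\partial_w^kH$ is bounded near $q$. The lemma follows from Leibniz's rule, since $b_j-\partial_j\delta=O(\delta)$.
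\end{proof}

We now show that $|\nabla^kX|\le C_k\delta^{-2}$ for every $k\ge1$. This implies that $X$ is smooth on $\oD$. The large exponential weight below is modelled on Kohn's \cite{Ko}.

Fix $k$, and let $t$ be a large number to be chosen later. The constants $c,C,r_0,r_1,r_2$ will not depend on $t$ or $\epsilon$. Put
\[
\vartheta(s)=s^2\Bigl(\frac s{s+\epsilon}\Bigr)^{N+k},\qquad
m_\epsilon=\max_D\ \vartheta(\delta)\,e^{t|z|^2}|\nabla^kX| .
\]
By Lemma~\ref{growth}, the maximum is attained at a point $x=x_\epsilon\in D$. It suffices to show that $m_\epsilon$ stays bounded as $\epsilon\to0$. Suppose instead that $m_\epsilon\to\infty$. Then $\delta(x)\to0$.

Let $Q=m_\epsilon e^{-t|z|^2}/\vartheta(\delta)$, so that $|\nabla^kX|\le Q$, with equality at $x$. From a point near $\partial D$, integrate along the inner normal over a length $1/t$. On this segment $e^{-t|z|^2}$ varies by a bounded factor. Also $\int_\delta^\infty ds/\vartheta(s)\le\delta/\vartheta(\delta)$. Taylor's formula therefore gives
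\[
\sum_{i<k}|\nabla^iX|+1\le C\delta Q+C_t ,
\]
where $C_t$ is independent of $\epsilon$. For small $\epsilon$ the last term is absorbed, since $\delta Q\ge m_\epsilon e^{-t}$.

A homogeneous polynomial is determined by its values on an open set of vectors. So near each boundary point, $|\nabla^kX|$ is dominated by finitely many $|\partial_e^kX|$ with $e$ as in Lemma~\ref{normal}. By compactness of $\partial D$, one of finitely many fields $Y=\partial_e^kX$ satisfies
\[
|Y(x)|\ge cQ(x),\qquad |Y|\le CQ,\qquad |Y\delta|\le C\delta Q
\]
on $R=\{|z-x|<r_0,\ \frac12\delta(x)<\delta<2\delta(x)\}$. Consider the holomorphic field $\tilde Y=Q(x)^{-1}\exp\bigl(2t\sum\bar x_j(z_j-x_j)\bigr)Y$. On $R$ it satisfies
\[
|\tilde Y(x)|\ge c,\qquad|\tilde Y|\le Ce^{-t|z-x|^2},\qquad|\tilde Y\log\delta|\le C .
\]
So its complex integral curve $\gamma$ with $\gamma(0)=x$ exists and stays in $R$ on a disc of radius $r_1$. There $|\gamma'|\le C$. By the Cauchy estimates, there is $r_2<r_1$ with $|\gamma'(r_2)|\ge c/2$ and $|\gamma(r_2)-x|\ge cr_2/2$. Hence $c/2\le C\exp(-tc^2r_2^2/4)$, which is false for large $t$.

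Thus $X$ is smooth on $\oD$, and its flow preserves $\partial D$. The remaining assertions follow from the smooth dependence of flows on parameters. The proposition is proved. \qed

\section{Proof of Proposition 1.2}

On the compact metrizable space $S^{\mathbb Z}\times\oD$ consider the homeomorphism $T(\omega,z)=(\sigma\omega,\omega_0(z))$, where $\sigma$ is the left shift. Write $g_k=\omega_{k-1}\circ\dots\circ\omega_0$. Put $t=c/2$ and
\[
\varphi(\omega,z)=-\log\lambda_{\omega_0}(z)+t|z|^2 .
\]
This function is continuous by Proposition~\ref{smooth}. Its Birkhoff sums are
\[
\varphi_k=-\log\lambda_{g_k}+t\sum_{i<k}|g_i|^2 .
\]
By subadditivity, the limit $\beta=\lim\frac1k\max\varphi_k$ exists, and $\beta\ge c$ by hypothesis. Every invariant probability measure $\mu$ satisfies $\int\varphi\,d\mu\le\beta$. Equality holds for a weak limit of averages over maximizing orbit segments, and hence for some ergodic measure. We fix such an ergodic $\mu$. Then
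\[
\chi:=\int\log\lambda_{\omega_0}\,d\mu=-\beta+t\int|z|^2d\mu\le-c/2 .
\]

Let $\xi=(\omega,q)$ be a $\mu$-typical point, and put $q_k=g_k(q)$. Since $\chi<0$, we have $\delta(q_k)\to0$. By recurrence, $q\in\partial D$. Put $A_k=dg_k(q)\in GL(n,\C)$ and $A_{k,j}=A_kA_j^{-1}$.

We use Oseledets' theorem in the following standard form (see \cite{BaP}). The space $\C^n$ at $\xi$ splits into subspaces on which $|A_kv|$ has an exact exponential rate, the same for $k\to+\infty$ and $k\to-\infty$. Let $\theta$ be a number that is not one of these exponents. Let $\Pi_j$ be the Oseledets projection at $T^j\xi$ onto the sum of the spaces with exponent less than $\theta$. Then for every $\eta>0$ there is $C$ such that
\begin{equation}\label{os}
\begin{aligned}
\|A_{k,j}\Pi_j\|&\le Ce^{\eta j+\theta(k-j)},&&0\le j\le k,\\
\|A_{k,j}(I-\Pi_j)\|&\le Ce^{\eta j+\theta(k-j)},&&0\le k\le j.
\end{aligned}
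\end{equation}
Given vectors $b_j$, $j\ge m$, the equation $e_{k+1}=A_{k+1,k}e_k+b_k$ for $k\ge m$ has the solution
\[
(\mathcal Gb)_k=\sum_{m\le j<k}A_{k,j+1}\Pi_{j+1}b_j-\sum_{j\ge k}A_{k,j+1}(I-\Pi_{j+1})b_j .
\]
By \eqref{os}, with $C$ independent of $m$,
\begin{equation}\label{green}
\|\mathcal Gb\|_\theta:=\sup_{k\ge m}e^{-\theta k}|(\mathcal Gb)_k|\le C\sum_{j\ge m}e^{(\eta-\theta)j}|b_j| ,
\end{equation}
whenever the right side is finite.

Extend the elements of $S$ to maps of $\C^n$ with uniformly bounded $C^2$ norms, and put $R_k(y)=\omega_k(q_k+y)-q_{k+1}-A_{k+1,k}y$. Then
\begin{equation}\label{rem}
R_k(0)=0,\qquad|R_k(y)-R_k(y')|\le C(|y|+|y'|)\,|y-y'| .
\end{equation}

The next lemma uses the usual construction of stable manifolds (cf.\ \cite{Ru}). What matters is that the stable manifold of $q$ enters $D$.

\begin{lem}\label{shadow}
There is $x\in D$ such that $|g_k(x)-q_k|$ tends to $0$ exponentially fast. The matrices $B_k=dg_k(x)$ satisfy
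\[
\|A_k\|\le C\|B_k\|,\qquad\log\|B_k^{-1}\|\ge-\chi k-o(k).
\]
\end{lem}

\begin{proof}
Choose $v$ in one of the Oseledets spaces with $\partial\delta(q)v=1$. We have $\partial\delta(q_k)A_kv=\lambda_{g_k}(q)$, and likewise for negative times. The forward times show that the exponent of $v$ is at least $\chi$, and the backward times show that it is at most $\chi$.

Choose $\theta\in(2\chi,\chi)$ that is not an exponent, and $\eta>0$ with $2\chi+3\eta<\theta$. Take $m=0$ and a small $s>0$. If $\|e\|_\theta\le s$, then $|sA_kv+e_k|\le Cse^{(\chi+\eta)k}$. By \eqref{green} and \eqref{rem}, the map
\[
e\mapsto\mathcal G\bigl((R_k(sA_kv+e_k))_k\bigr)
\]
has size $O(s^2)$ and Lipschitz constant $O(s)$ on this ball. So it has a fixed point $e$, and $q_k+sA_kv+e_k$ is an orbit. Its initial point $x=q+sv+O(s^2)$ lies in $D$. Moreover $|g_k(x)-q_k|\le Ce^{-\epsilon k}$ with $\epsilon=-\chi-\eta>0$.

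It follows that $\Gamma_k=d\omega_k(g_k(x))-A_{k+1,k}$ is $O(e^{-\epsilon k})$. Let $u\neq0$ lie in any Oseledets space, with exponent $\chi'$. Choose a new $\theta\in(\chi'-\epsilon,\chi')$ that is not an exponent, and a new $\eta>0$ with $2\eta<\theta-\chi'+\epsilon$. By \eqref{green}, the affine map
\[
e\mapsto\mathcal G\bigl((\Gamma_k(A_ku+e_k))_k\bigr)
\]
is well defined, and it is a contraction for $\|\cdot\|_\theta$ when $m$ is large. Its fixed point satisfies $A_ku+e_k=B_ku'$ for $k\ge m$ and some vector $u'$. Since $\theta<\chi'$, we get $|B_ku'|/|A_ku|\to1$. Letting $u$ run through a basis gives the first inequality. Taking $u=v$ gives the second.
\end{proof}

\begin{lem}\label{cesaro}
We have $\sup_k\|A_k\|<\infty$ and $\frac1k\sum_{i<k}\|A_i\|^2\to0$.
\end{lem}

\begin{proof}
By Lemma~\ref{shadow}, it suffices to prove both statements for $B_k$. The first is the Cauchy estimate at $x$. For the second, consider the plurisubharmonic functions
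\[
\phi_k=\log\|(dg_k)^{-1}\|+t\sum_{i<k}|g_i|^2
\]
on $D$. The Cauchy estimates for $g_k^{-1}$ give $\|(dg_k)^{-1}\|\le C/(\delta\circ g_k)$. So on a fixed ball $B\Subset D$ centred at $x$,
\[
\phi_k\le\varphi_k(\omega,\cdot)+C\le\beta k+o(k).
\]
At the centre, Lemma~\ref{shadow} and Birkhoff's theorem give
\[
\phi_k(x)\ge-\chi k+tk\int|z|^2d\mu-o(k)=\beta k-o(k).
\]
The mean of $|g_i|^2$ over $B$ is at least $|g_i(x)|^2+c'\|B_i\|^2$, where $c'>0$ depends only on $B$. Hence the mean of $\phi_k$ over $B$ is at least $\phi_k(x)+tc'\sum_{i<k}\|B_i\|^2$. Therefore $\sum_{i<k}\|B_i\|^2=o(k)$.
\end{proof}

\begin{lem}\label{neg}
All Lyapunov exponents of $\mu$ are negative.
\end{lem}

\begin{proof}
For almost every $\xi$, the number $K(\xi)=\sup_{k\ge0}\|A_k(\xi)\|$ is finite. The norm $|v|_\xi=\sup_{k\ge0}|A_k(\xi)v|$ satisfies $|v|\le|v|_\xi\le K(\xi)|v|$. Let $\alpha_k(\xi)$ be the logarithm of the norm of $A_k(\xi)$, taken from $|\cdot|_\xi$ to $|\cdot|_{T^k\xi}$. The sequence $\alpha_k$ is subadditive and non-positive, and
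\[
\|A_k(\xi)\|/K(\xi)\le e^{\alpha_k(\xi)}\le K(T^k\xi)\,\|A_k(\xi)\| .
\]
By Birkhoff's theorem, $K(T^k\xi)$ is bounded along a set of times of positive density. By Lemma~\ref{cesaro}, $\|A_k(\xi)\|\to0$ along a set of times of density one. So for almost every $\xi$, some $\alpha_k(\xi)$ is negative. Hence $\int\alpha_k\,d\mu<0$ for some $k$. Kingman's theorem gives $\lim\alpha_k/k<0$ almost everywhere, and the lemma follows.
\end{proof}

Finally, choose $\theta<0$ larger than all the exponents, and $\eta<-\theta$. Then $\Pi_j=I$ in \eqref{os}. Let $L_ke^{\theta k}$ be the Lipschitz constant of the extended map $g_k$ on the closed ball $\bar B(q,r)$. The displacements $y_k=g_k(q+y_0)-q_k$ satisfy
\[
y_k=A_ky_0+\sum_{j<k}A_{k,j+1}R_j(y_j).
\]
By \eqref{os} and \eqref{rem},
\[
L_k\le C+Cr\sum_{j<k}e^{(\eta+\theta)j}L_j^2 .
\]
For small $r$, induction gives $L_k\le2C$ for all $k$. By recurrence, there is $k\ge1$ with $|q_k-q|<r/2$ and $2Ce^{\theta k}<1/2$. Then $g_k\in S^k$ maps $\bar B(q,r)$ into its interior with Lipschitz constant less than $1/2$. It also maps the non-empty closed set $\partial D\cap\bar B(q,r)$ into itself. Its fixed point therefore lies on $\partial D$ and is a sink.

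The proposition is proved. \qed

\end{document}
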